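\documentclass[11pt, a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\dft}[1]{\textbf{\textit{#1}}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Switch}{\textbf{Switch}}
\newcommand{\Visit}{\textbf{Visit}}
\newcommand{\Schedule}{\textbf{Schedule}}
\newcommand{\GreedySplit}{\textbf{GreedySplit}}
\newcommand{\FractionalSplit}{\textbf{FractionalSplit}}

\title{Exact stable matchings in subquadratic time\\ and in sublinear rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that each of $n$ men and $n$ women is a processor holding only its own preference list. For complete lists, the Gale--Shapley algorithm finds a stable matching in $\Ot(n^2)$ time, and gathering all the lists in one place takes $O(n)$ communication rounds. Ostrovsky and Rosenbaum pointed out that no distributed algorithm was known to beat quadratic time, and they improved both bounds by tolerating blocking pairs. We improve both bounds without tolerating any. We give randomized algorithms that find the man-optimal stable matching, one in $\Ot(n^{3/2})$ time with local computation included, and one in $\Ot(n^{3/4})$ rounds. The first comes from a parallel algorithm that handles incomplete lists with $m$ acceptable pairs in time $m^{1+o(1)}/\sqrt p$ on any number $p\le\sqrt m$ of processors. To our knowledge, these are the first algorithms for worst-case complete preferences that use subquadratic time on $O(n)$ processors, or a polynomially sublinear number of rounds.
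\end{abstract}

\section{Introduction}

\subsection{Historical Background}

In the stable marriage problem of Gale and Shapley \cite{GS62}, $n$ men and $n$ women rank their acceptable partners. The task is to match them so that no two players would rather be with each other than with their partners. The Gale--Shapley algorithm does this with at most $n^2$ proposals, and $\Omega(n^2)$ Boolean queries are needed in the worst case \cite{GNOR19}. The lower bound leaves open how far the work can be shared. The proposal algorithm shares it poorly, since almost all proposals may belong to a single chain of rejections. Early parallel algorithms for $n$ processors \cite{TL84,Quinn85} have a quadratic worst case.

Ostrovsky and Rosenbaum \cite{OR15} considered the setting in which every player is a processor, and distinguished two costs. One is the number of \dft{rounds} of short messages. The other is the \dft{synchronous run-time}, which also charges for local computation. With complete lists, a player can learn the whole instance in $O(n)$ rounds, but must then spend quadratic time on it. They noted that no distributed algorithm with a better run-time was known. Their own algorithm runs in $\Ot(n)$ time and polylogarithmically many rounds, but allows an $\varepsilon$-fraction of the acceptable pairs to be blocking. Chang and Chatterjee \cite{CC26} recently reached that guarantee in a constant number of rounds, using shared randomness. Earlier, Flor\'een et al.\ \cite{FKPS10} had treated bounded lists.

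Less is known about exact stability. On specially built incomplete graphs of small diameter, it requires $\tilde\Omega(\sqrt n)$ rounds \cite{KP09}. For complete lists there are faster algorithms when the preferences come from edge weights \cite{AGL10} or are similar to one another \cite{KW16}. The problem is complete for the comparator circuit class CC \cite{MS92,Sub94,CFL14}, and is not known to be in NC. Feder, Megiddo and Plotkin \cite{FMP00} solve it in parallel time $\Ot(\sqrt m)$ on polynomially many processors, where $m$ is the number of acceptable pairs. For complete lists, their bound is $\Ot(n)$ interior point iterations on $n^2$ variables, which improves neither of the two distributed bounds.

\subsection{Overview of Results}

Throughout, $\Ot$ hides factors polylogarithmic in $n$.

\begin{thm}\label{thm:main}
For complete preference lists, the man-optimal stable matching can be computed with high probability
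\begin{enumerate}
\item[(a)] by a distributed algorithm with synchronous run-time $\Ot(n^{3/2})$;
\item[(b)] by a distributed algorithm that uses $\Ot(n^{3/4})$ rounds in the CONGEST model.
\end{enumerate}
The same holds for incomplete lists if every man can exchange messages with every woman.
\end{thm}

Part (a) settles the run-time question of \cite{OR15} for complete lists. It follows from a trade-off that holds for all instances.

\begin{thm}\label{thm:pram}
For an instance with $m$ acceptable pairs and any $1\le k\le n$, the man-optimal stable matching can be computed with high probability on a PRAM with work $\Ot(mk)$ and depth
\[
\Ot\left(m/k+k\cdot\min\{n,\,m^{1/2+o(1)}\}\right).
\]
In particular, $p\le\sqrt m$ processors suffice to compute it in time $m^{1+o(1)}/\sqrt p$.
\end{thm}

Our algorithms compute more than one matching. We write the instance as a closed network of comparators and decompose the network into an ordered list of cycles, which we call a \emph{schedule}. A schedule describes all stable matchings at once. Its advantage is that it can be repaired. When two wires are exchanged, the schedule may change everywhere, yet we can recompute it with near-linear work and logarithmically many reachability computations.

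This makes divide and conquer possible. We find an approximate solution with about $k$ defects, and exchange about $k$ pairs of wires to make it exact. It then cuts the network into two independent pieces. We schedule both in parallel and undo the exchanges one at a time. For part (a), the approximate solution comes from a proposal process that keeps $k$ proposals in motion. For part (b), it comes from a regularized fractional matching, computed in $\Ot(n/k)$ rounds.

Several ingredients are due to others. The comparator description of stable marriage is from \cite{MS92,Sub94}. Our cycles play the role of the rotations of Irving and Leather \cite{IL86}, and Hu and Garg \cite{HG19} showed how to eliminate an exposed rotation in NC. The passage between walks and ordered cycles is that of Viennot \cite{Vie86} and Wilson \cite{Wil96}. Ordered depth-first search in acyclic graphs is known to be in NC \cite{dlTK95}; our low-work version uses random pivots in the manner of \cite{FHP00}. Making progress in bulk and then repairing the remaining defects singly is a familiar pattern \cite{GPV93,MS92}. Section \ref{sec:rounds} builds on the linear programming theory of stable matchings \cite{RRV93,TS98,FMP00}.

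Section \ref{sec:prelim} introduces the models and the networks. Section \ref{sec:description} describes the algorithm and proves it correct. Section \ref{sec:performance} bounds its cost and proves Theorems \ref{thm:pram} and \ref{thm:main}(a). Section \ref{sec:rounds} proves Theorem \ref{thm:main}(b), using a numerical routine analyzed in Appendix \ref{sec:solver}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Stable and nearly stable matchings}

An \dft{instance} is a bipartite graph of men and women in which every player strictly orders his or her incident edges. The input has at most $n$ players on each side, $m$ edges, and no isolated players. Auxiliary instances may have parallel edges and isolated players.

A matching $M$ \dft{dominates} an edge $e$ at an endpoint $v$ if $v$ has an edge in $M$ that $v$ strictly prefers to $e$. Let $V(M)$ be the set of matched players. For a set $X$ disjoint from $V(M)$, we call $M$ \dft{$X$-stable} if every edge outside $M$ is dominated at an endpoint or has an endpoint in $X$. A \dft{stable} matching is an $\varnothing$-stable one. Every instance has a stable matching \cite{GS62}. It is \dft{man-optimal} if no man does better in another stable matching.

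\subsection{Computational model}

In the CONGEST model, the players have distinct $O(\log n)$-bit identifiers and may send one $O(\log n)$-bit word over each link in each round. Our network is always $K_{n,n}$. The synchronous run-time is the sum, over all rounds, of the longest time that a player spends on the round. Reading or writing a message takes unit time.

We describe the algorithms on a PRAM. A computation is \dft{light} if it has near-linear work and polylogarithmic depth. Sorting, prefix sums, list ranking and pointer jumping are light.

\begin{lem}[Simulation]\label{lem:sim}
On $K_{n,n}$:
\begin{enumerate}
\item[(a)] a PRAM algorithm with polynomial work $W$ and depth $T$ can be run in synchronous time $\Ot(W/n+T+n)$ with high probability;
\item[(b)] a light computation on $\Ot(n^2)$ words, spread evenly over the men, takes $\Ot(1)$ rounds.
\end{enumerate}
\end{lem}
\begin{proof}
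The players first number each side by sorting the identifiers.

For (a), Brent's principle gives $\Ot(W/n+T)$ steps on $\Theta(n)$ processors. Ranade \cite{Ran91} emulates each such step on a butterfly network with as many nodes, in $O(\log n)$ time with high probability. The men act as the nodes, and woman $j$ relays the messages addressed to man $j$. Loading the lists takes $\Ot(n)$ time.

For (b), the men simulate a complete network: a message from man $i$ to man $j$ passes through woman $i+j \bmod n$. On a complete network, $n^2$ keys can be sorted in $O(1)$ rounds \cite{Len13}, and hence $\Ot(n^2)$ keys in $\Ot(1)$ rounds. A PRAM step is carried out by sorting the memory cells and the requests together by address, answering the requests with a prefix scan, and sorting back.
\end{proof}

\subsection{Searches}

A \dft{search of width $N$} is the following problem. We are given a collection of acyclic digraphs with marked sources, and must find the nodes reachable from the sources. The nodes of each digraph are numbered so that edges go from larger to smaller numbers. They are also partitioned into at most $N$ directed paths. All our searches have $\Ot(m)$ nodes and edges in total.

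\begin{lem}[Cost of a search]\label{lem:search}
A search of width $\Ot(n)$ can be done
\begin{enumerate}
\item[(a)] with work $\Ot(m)$ and depth $\Ot(\min\{n,m^{1/2+o(1)}\})$, with high probability;
\item[(b)] in $\Ot(\sqrt n)$ rounds on $K_{n,n}$.
\end{enumerate}
\end{lem}
\begin{proof}
For each of the given paths, keep a pointer to the largest node on it that is known to be reachable. All smaller nodes on that path are then reachable too.

(a) In one phase, follow the edges leaving all newly reached nodes and raise the pointers. Every edge is followed once. Any reachable node is reached by a route that meets each given path in at most one stretch, so $\Ot(n)$ phases suffice. The other bound is the theorem of Jambulapati, Liu and Sidford \cite{JLS19}: single-source reachability in a digraph with $s$ nodes and $t$ edges can be solved with work $\Ot(t)$ and depth $s^{1/2+o(1)}$, with high probability. Apply it to the union of the digraphs with a common source added.

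(b) Read the sources of a digraph, and then its edges in decreasing order of their tails. If the tail of an edge is at or below the pointer of its path, mark the head and raise the head's pointer if necessary. One pass suffices, because all edges entering the tail or a larger node have already been read. The pass needs only $\Ot(n)$ words of state.

Concatenate these lists for all the digraphs and cut the result into $\lceil\sqrt n\rceil$ blocks of $\Ot(n^{3/2})$ words. Send each block to a different man, which takes $\Ot(\sqrt n)$ rounds. These men perform the pass in turn. Each hands the state to the next in $\Ot(1)$ rounds by spreading it over all his links. They return the marks in $\Ot(\sqrt n)$ rounds, and a light computation extends the marks down the paths.
\end{proof}

\subsection{Networks and schedules}

A \dft{network} is a directed multigraph, possibly with loops, in which each vertex has in-degree and out-degree both one or both two. Vertices of degree two are \dft{gates}. One arc leaving each gate is \dft{red}, and the other is \dft{blue}. A network is \dft{reduced} if all its vertices are gates. To reduce a network, we suppress the vertices of degree one and set aside any cycles without gates.

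A set $S$ of arcs is a \dft{prefix set} if it contains the red arc of every gate whose blue arc it contains. Its \dft{imbalance} is
\[
\partial(S)=\sum_v\abs{\mathrm{in}_S(v)-\mathrm{out}_S(v)}.
\]
A prefix set with imbalance zero is \dft{closed}. If we regard membership in a closed set as a bit, each gate is a comparator. Its red arc carries the OR of its inputs, and its blue arc carries the AND.

\begin{dfn}
A \dft{schedule} is an ordered partition $C_1,\dots,C_r$ of the arcs into simple directed cycles, such that the red arc of each gate lies in an earlier cycle than its blue arc. The \dft{call graph} $\Gamma$ has the cycles as its nodes. For each gate it has an edge, or \dft{call}, from the cycle containing the blue arc to the cycle containing the red arc.
\end{dfn}

The call graph is acyclic. A schedule of the reduced form of a network gives a schedule of the network, with the gateless cycles inserted anywhere.

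\begin{lem}[Closed sets]\label{lem:closed}
Given a schedule, the closed sets are exactly the unions of families of cycles that are closed under calls.
\end{lem}
\begin{proof}
Such a union is clearly closed. Conversely, let $S$ be closed, and suppose that each of $C_1,\dots,C_{i-1}$ lies inside $S$ or is disjoint from it. Let $f\in S\cap C_i$ enter $v$, and let $f'$ be the next arc of $C_i$. Removing the earlier cycles leaves $S$ balanced, so some arc of $S$ outside those cycles leaves $v$. Either this arc is $f'$, or it is blue and $f'$ is red. In both cases $f'\in S$. Thus $C_i$ also lies inside $S$ or is disjoint from it. Closure under calls is the prefix property.
\end{proof}

A \dft{track} is a directed trail whose colored arcs all have the same color. A network has \dft{width} $N$ if it comes with a partition of its arcs into at most $N$ tracks. Reduction preserves the width: give each merged arc to the track of its first piece.

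Consider consecutive arcs $f,f'$ of a track. If $f'$ is red, the cycle of $f$ equals or calls the cycle of $f'$. If $f'$ is blue, the reverse holds. If $f'$ is uncolored, the two cycles are equal. So the cycles that meet one track lie on a directed path in $\Gamma$. Assign each cycle to one of the tracks it meets.

For a set $U$ of cycles, let $\Gamma_U$ consist of the calls within $U$, together with an edge from each cycle of $U$ to the previous cycle of $U$ assigned to the same track. Both $\Gamma_U$ and its reverse are inputs to a search of width $N$. Moreover,
\begin{equation}\label{eq:sandwich}
\text{reachable in $\Gamma$ within $U$}\ \Longrightarrow\ \text{reachable in $\Gamma_U$}\ \Longrightarrow\ \text{reachable in $\Gamma$}.
\end{equation}

\begin{lem}[Reduction]\label{lem:reduction}
A light computation turns an instance into a reduced network with $\Ot(m)$ gates and width $\Ot(n)$. Given a schedule of this network, one search and a light computation yield the man-optimal stable matching.
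\end{lem}
\begin{proof}
Create a gate for each edge. Thread blue arcs through each man's gates in his order of preference, and red arcs through each woman's gates in hers. The last arc of each player enters Batcher's sorting network \cite{Bat68}, which has one wire per player and $O(n\log^2 n)$ comparators, and moves ones to the front. Each output of the sorter is the \emph{entry arc} into the first gate of one player, with the men's outputs in front. Each list gives one track, and each arc leaving a comparator is a track by itself.

Call a closed set \emph{proper} if it contains the entry arcs of all men and of no women. In a proper set, each man's bit starts at $1$ and each woman's at $0$. At a gate where the man's bit is $1$ and the woman's is $0$, both bits flip. At every other gate both are unchanged. The gates where bits flip thus form a matching. It dominates every other edge, so it is stable.

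Conversely, a stable matching defines such bits along the lists. The number of ones entering the sorter then equals the number of men, so the bits extend to a proper set.

By Lemma \ref{lem:closed}, one search finds the least closed set containing the men's entry arcs. It is contained in every proper set, and proper sets exist, so it is proper. Every man's bit flips at least as early in it as in any other proper set. Its matching is therefore man-optimal.
\end{proof}

\section{Algorithm description}\label{sec:description}

It remains to compute a schedule. The main routine \Schedule\ calls a splitting routine to divide the network, and calls \Switch\ to combine the results.

\subsection{The \Switch\ subroutine}

Let $a$ and $b$ be distinct vertices of degree one. To \dft{switch} them is to exchange the tails of their outgoing arcs. Doing this twice restores the network. Algorithm \ref{alg:switch} updates a schedule after a switch.

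It uses the \dft{loop erasure} of a walk. Start with a path consisting of the first vertex, and append the arcs of the walk one by one. Whenever a cycle is formed, remove it. A closed walk is in this way decomposed into an ordered list of simple cycles.

\begin{algorithm}
\caption{\Switch$(a,b)$, given a schedule $C_1,\dots,C_r$}\label{alg:switch}
\begin{description}
\item[Step 1:] If $a$ and $b$ lie on the same cycle, replace it by the two cycles into which the switch breaks it, and stop. Otherwise, name them so that $a\in C_i$ and $b\in C_j$ with $i<j$.
\item[Step 2:] Let $\Gamma'$ be the call graph restricted to $C_{i+1},\dots,C_r$. In the old network, let $W$ be the closed walk traced by \Visit$(C_j,b)$, defined as follows.

\Visit$(C,v)$ goes once around $C$, starting from $v$. Before taking a blue arc out of a gate $h$, it checks whether the red arc of $h$ lies on an unvisited cycle $A$ of $\Gamma'$. If so, it first performs \Visit$(A,h)$.
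\item[Step 3:] In the switched network, let $W'$ be the closed walk that goes from $b$ to $a$ along the arcs of $C_i$, and then from $a$ to $b$ along the arcs of $W$.
\item[Step 4:] Output $C_1,\dots,C_{i-1}$, then the cycles of the loop erasure of $W'$ in order of removal, then the unvisited cycles of $\Gamma'$ in their old order.
\end{description}
\end{algorithm}

\begin{lem}[\Switch\ guarantee]\label{lem:switch}
\Switch\ outputs a schedule of the switched network.
\end{lem}
\begin{proof}
Step 1 is correct because a simple cycle contains at most one outgoing arc of each gate. In the other case, the output partitions the arcs into simple cycles, and we must check the order at each gate.

When \Visit\ examines a call from $C$ to $A$, every cycle in progress is $C$ or later than $C$, whereas $A$ is earlier. Thus $A$ is either unvisited or finished. It follows that whenever $W'$ takes a blue arc, the corresponding red arc lies in $C_1,\dots,C_{i-1}$ or has already been taken by $W'$. In the latter case, the walk has returned to the gate since taking the red arc. So that arc is erased before the blue arc is appended.

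If the blue arc lies outside $W'$, then its old cycle is kept. Every cycle that preceded it in the old order still precedes it or has been absorbed into an earlier part of the output. This proves the claim.
\end{proof}

\subsection{The \GreedySplit\ subroutine}

\begin{dfn}
A \dft{$d$-split} of a reduced network with $g$ gates is a prefix set $S$ with $\partial(S)\le d$ such that at most $\frac{639}{640}g$ gates have both outgoing arcs in $S$, and at most $\frac{639}{640}g$ gates have neither.
\end{dfn}

The \dft{excess} of a gate $v$ is $\max\{0,\mathrm{in}_S(v)-\mathrm{out}_S(v)\}$. The total excess is $\partial(S)/2$. Units of excess behave like free men in the Gale--Shapley algorithm, and \GreedySplit\ starts new ones whenever fewer than $k$ remain.

\begin{algorithm}
\caption{\GreedySplit$(H,k)$, for a reduced network $H$ with $g$ gates}
\begin{description}
\item[Step 1:] If $g\le 2k$, output the set of red arcs and stop. Otherwise, let $S=\varnothing$, and list the arcs with all red arcs first.
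\item[Step 2:] While $\abs S<g$, add $k$ arcs to $S$ as follows. First, every gate simultaneously adds as many of its unused outgoing arcs as it has excess, red before blue. Then the first unused arcs of the list make up the remainder.
\item[Step 3:] Output $S$.
\end{description}
\end{algorithm}

\begin{lem}[\GreedySplit\ guarantee]\label{lem:greedy}
\GreedySplit\ outputs a $2k$-split. It uses work $\Ot(g)$ and $O(1+g/k)$ iterations, each of polylogarithmic depth.
\end{lem}
\begin{proof}
The set of red arcs has imbalance at most $g$ and contains exactly one outgoing arc of each gate. So assume that $g>2k$.

Suppose the total excess is at most $k$ before an iteration. A gate has at least as many unused outgoing arcs as it has excess, so the iteration is well defined. Afterwards, the excess of each gate is at most the number of new arcs entering it. The total is thus again at most $k$. At the end $g\le\abs S\le 3g/2$, so at most $3g/4$ gates have both arcs in $S$ and at most $g/2$ have neither. With a balanced tree counting the unused arcs, an iteration takes work $\Ot(k)$.
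\end{proof}

\subsection{The \Schedule\ algorithm}

\begin{algorithm}
\caption{\Schedule$(H)$, for a reduced network $H$}
\begin{description}
\item[Step 1:] If $H$ has no gates, return the empty schedule. Otherwise, compute a $d$-split $S$.
\item[Step 2:] At each gate $v$, choose $\abs{\mathrm{in}_S(v)-\mathrm{out}_S(v)}$ entering arcs. Choose them from $S$ if $\mathrm{in}_S(v)$ is the larger number, and from outside $S$ otherwise. Subdivide each chosen arc by a new vertex, and reverse the membership in $S$ of its second half. Cut the tracks at the new vertices.
\item[Step 3:] Pair each new vertex entered by an arc of $S$ with a new vertex left by an arc of $S$, and switch all the pairs. Call the result $H^*$.
\item[Step 4:] Let $H_1$ be the network formed by the arcs of $S$, and $H_0$ the network formed by the other arcs. Reduce both, and schedule them recursively in parallel. List the cycles of $H_1$ before those of $H_0$.
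\item[Step 5:] Undo the switches of Step 3 one at a time using \Switch. Suppress the new vertices.
\end{description}
\end{algorithm}

\begin{lem}[\Schedule\ guarantee]\label{lem:schedule}
\Schedule\ returns a schedule. If $H$ has $g$ gates and width $N$, then $H_1$ and $H_0$ have at most $\frac{639}{640}g$ gates each and at most $g$ together. They have width $N+d$, as does every network in Step 5. That step makes at most $d/2$ calls to \Switch, on networks of size $O(g)$.
\end{lem}
\begin{proof}
After Step 2 every old vertex is balanced. Each of the $\partial(S)\le d$ new vertices has exactly one of its two arcs in $S$. The differences $\mathrm{in}_S-\mathrm{out}_S$ sum to zero, so the pairing in Step 3 exists. Hence $S$ is closed in $H^*$, and $H_1$ and $H_0$ are networks.

The gates of $H_1$ are those with both outgoing arcs in $S$, and the gates of $H_0$ are those with neither. Every other gate has its red arc in $H_1$ and its blue arc in $H_0$. So Step 4 yields a schedule of $H^*$. By Lemma \ref{lem:switch}, Step 5 yields a schedule of $H$.

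Step 2 creates at most $d$ additional tracks. No track passes through a new vertex, so switching preserves the tracks. Since blue arcs carry ANDs and red arcs carry ORs, membership in $S$ is monotone along each track of $H^*$. Each track therefore contributes at most one track to $H_1$ and at most one to $H_0$.
\end{proof}

\section{Performance guarantees}\label{sec:performance}

As written, \Switch\ is sequential. We show that its two main steps can be done in parallel without a substantial increase in work.

\subsection{Computing the walk}

\begin{lem}\label{lem:walk}
In a network of size $\Ot(m)$ and width $N$, the walk $W$ can be computed by $O(\log m)$ searches of width $N$ and light computations, with high probability.
\end{lem}
\begin{proof}
\Visit\ is a depth-first search of $\Gamma'$. Each cycle examines its calls in cyclic order, starting at the gate where it was entered. Since $\Gamma'$ is acyclic, we have the following fact.
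\begin{quote}
(F) Once a cycle is finished, so is every cycle that it reaches in $\Gamma'$.
\end{quote}
A path in $\Gamma$ between two cycles of $\Gamma'$ stays in $\Gamma'$, so \eqref{eq:sandwich} applies with $\Gamma'$ in place of $\Gamma$.

The call through which a cycle is discovered is its \emph{entry}. It suffices to find all entries. Indeed, $W$ changes cycle whenever it arrives at the gate of an entry, and follows its current cycle everywhere else. List ranking then gives $W$.

We find the entries recursively. A \emph{task} is a pair $(U,L)$ with the following properties.
\begin{enumerate}
\item[(i)] $U$ is a set of visited cycles, and every cycle whose entry comes from $U$ belongs to $U$.
\item[(ii)] $L$ is a list of calls into $U$ from outside, in the order in which \Visit\ examines them. It includes every entry into $U$ from outside.
\end{enumerate}
By (i), no cycle of $U$ is in progress when a call of $L$ is examined. In the first task, $U$ consists of the other cycles that $C_j$ reaches in $\Gamma'$, found by one search, and $L$ lists the calls of $C_j$ into $U$.

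Choose $A\in U$ uniformly at random. Let $X_1,\dots,X_q=A$ be the cycles of $U$ in progress at the moment when $A$ is discovered. By (i) they are consecutive on the stack, and the entry of $X_1$ is in $L$. Use a search to find the set $R$ of cycles that reach $A$ in $\Gamma_U$. By \eqref{eq:sandwich}, $R$ contains all the $X_t$, and every cycle of $R$ reaches $A$ in $\Gamma'$.

We claim that the entry of $X_1$ is the first call of $L$ with head in $R$, and that the entry of $X_{t+1}$ is the first call examined by $X_t$ with head in $R$. Indeed, any earlier call into $U$ has a head that is finished before $A$ is discovered. By (F), such a head does not reach $A$. Now let each call into $U$ point to the first call with head in $R$ that its own head would examine if entered by that call. Pointer jumping recovers $X_1,\dots,X_q$ and their entries.

Let $L_1$ list the earlier calls just mentioned: those of $L$, then those of $X_1,\dots,X_{q-1}$. Let $U_1$ be the set of cycles of $U$ that are finished when $A$ is discovered. Each of them is reached from a head of $L_1$ by a sequence of entries within $U$. Conversely, by (F), everything reachable in $\Gamma'$ from those heads is finished. So by \eqref{eq:sandwich}, a search in $\Gamma_U$ finds exactly $U_1$.

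Let $U_2=U\setminus(U_1\cup\{X_1,\dots,X_q\})$. These are the cycles of $U$ discovered after $A$. Let $L_2$ list the calls into $U_2$ that $X_q,\dots,X_1$ have yet to examine, in this order, followed by the remaining calls of $L$ into $U_2$. Both $(U_1,L_1)$ and $(U_2,L_2)$ satisfy (i) and (ii), and we solve them in parallel.

The set $U_1$ precedes $A$ in the order of discovery, and $U_2$ follows it. As in randomized quicksort, the recursion therefore has depth $O(\log m)$ with high probability. The sets $U$ on one level are disjoint, and a task involves only calls with heads in its own set. Thus an entire level takes two searches and a light computation.
\end{proof}

\subsection{Computing the loop erasure}

\begin{lem}\label{lem:erase}
The loop erasure of a walk can be found by a light computation.
\end{lem}
\begin{proof}
We solve a more general problem. Given a simple path $P$ followed by a walk $Q$, find for each arc the step of $Q$, if any, at which it is erased. Sorting the arcs by this step gives the cycles in order.

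First suppress the inner vertices of $P$ that $Q$ does not visit. No cycle closes at such a vertex, so the two arcs at it are erased together or not at all. The problem now has size $O(\abs Q)$, and it is trivial if $\abs Q=1$.

Otherwise, cut $Q$ into halves $Q_1$ and $Q_2$. The path $P_1$ that remains after processing $PQ_1$ has the usual last-visit description. Begin at the first vertex, and repeatedly jump to the last visit of the current vertex and take the next arc, until the walk ends. Sorting and pointer jumping therefore compute $P_1$. Now solve $(P,Q_1)$ and $(P_1,Q_2)$ in parallel. The recursion has logarithmic depth, and each level has linear total size.
\end{proof}

\subsection{Run-time guarantee}

\begin{proof}[Proof of Theorem \ref{thm:pram}]
Apply Lemma \ref{lem:reduction}, and run \Schedule\ with \GreedySplit, so that $d=2k$. By Lemma \ref{lem:schedule}, there are $O(\log m)$ levels of recursion. The networks on one level have total size $\Ot(m)$, and all widths are $\Ot(n+k)=\Ot(n)$.

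We run all calls on one level in lockstep and combine their searches. By Lemma \ref{lem:greedy}, the splits on a level take work $\Ot(m)$ and depth $\Ot(1+m/k)$. Steps 2--4 are light, apart from the recursion. By Lemmas \ref{lem:walk} and \ref{lem:erase}, Step 5 takes $\Ot(k)$ searches and light computations. Lemma \ref{lem:search}(a) gives the stated work and depth. For $p\le\sqrt m$ processors, take $k=\lceil\sqrt p\rceil$ and apply Brent's principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Take $k=\lceil\sqrt n\rceil$ in Theorem \ref{thm:pram}. Since $m\le n^2$, the work is $\Ot(n^{5/2})$ and the depth is $\Ot(n^{3/2})$. Now apply Lemma \ref{lem:sim}(a).
\end{proof}

\section{Sublinearly many rounds}\label{sec:rounds}

Each switch takes $\Ot(\sqrt n)$ rounds, but \GreedySplit\ needs about $m/k$ iterations. In this section we replace it by a routine \FractionalSplit, whose number of steps depends on the width instead of the size.

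\begin{lem}[\FractionalSplit\ guarantee]\label{lem:fractional}
For a reduced network of size $\Ot(m)$ and width $N$, and for $1\le k\le N$, an $O(k\log m)$-split can be computed by a sequence of $\Ot(N/k)$ light computations.
\end{lem}

We turn the network back into an instance, and find an $X$-stable matching with $X$ small by repeatedly discarding about half of the edges. A barrier term in the fractional solution ensures that the resulting prefix set divides the gates evenly enough.

\subsection{Fractional matchings}

Fix an instance, and let $x$ be a vector indexed by its edges. Write $x(v)$ for the sum of $x_e$ over the edges at $v$. Let $a_e$ be the sum over the edges that the man of $e$ strictly prefers to $e$, and let $b_e$ be the corresponding sum for the woman. Define a matrix $D$ by
\[
(Dx)_e=a_e+b_e+x_e.
\]
A matching with indicator vector $z$ is stable exactly when $Dz\ge1$. Of two distinct edges at a player, exactly one is preferred to the other. This gives the identity
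\begin{equation}\label{eq:identity}
x^{\top}Dz+z^{\top}Dx=\sum_v x(v)z(v)\qquad\text{for all vectors }x,z,
\end{equation}
which underlies the duality theory of \cite{RRV93}.

\begin{lem}\label{lem:lipschitz}
If $M$ is stable and $M'$ is $X$-stable, then $\abs{V(M)\,\triangle\,V(M')}\le2\abs X$.
\end{lem}
\begin{proof}
Let $z,z'$ be the indicator vectors. Then $z'^{\top}Dz\ge\abs{M'}$. At most $\abs X$ edges of $M$ meet $X$, so $z^{\top}Dz'\ge\abs M-\abs X$. By \eqref{eq:identity}, $\abs{V(M)\cap V(M')}\ge\abs M+\abs{M'}-\abs X$.
\end{proof}

The next lemma is proved in Appendix \ref{sec:solver}.

\begin{lem}\label{lem:solver}
Let $\mu,\beta\in(0,1]$ be at least inverse polynomial in $n$, and suppose that every player has degree at most $1/\mu$. A sequence of $\Ot(1/\beta)$ light computations finds $x>0$ such that $x(v)\le5$ for all $v$, and the slacks $s_e=(Dx)_e-1$ satisfy
\[
\mu/2\le x_es_e\le2\mu+\beta x_e\qquad\text{for all }e.
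\]
\end{lem}

\subsection{Discarding edges}

Let $x$ be given by Lemma \ref{lem:solver}, and put $\gamma=\sum_e x_es_e$. Following Teo and Sethuraman \cite{TS98}, give each edge two intervals,
\[
P_e=[a_e,\ a_e+x_e]\qquad\text{and}\qquad Q_e=[1-b_e-x_e,\ 1-b_e].
\]
The intervals $P_e$ of a man $v$ tile $[0,x(v)]$ from left to right. The intervals $Q_e$ of a woman $v$ tile $[1-x(v),1]$ from right to left. Also, $P_e$ is $Q_e$ shifted to the right by $s_e>0$. Hence the function
\[
f_e(c)=\abs{P_e\cap[c,\infty)}-\abs{Q_e\cap[c,\infty)}
\]
is nonnegative and has integral $x_es_e$. It vanishes outside $[1-b_e-x_e,\,a_e+x_e]$. For $c\in[0,1]$, the sum $f=\sum_e f_e$ is
\begin{equation}\label{eq:flux}
f(c)=\sum_{\text{men }v}\max\{0,x(v)-c\}-\sum_{\text{women }v}\min\{x(v),1-c\}.
\end{equation}
This function is convex, so $f(c)$ is at most its average over $[c-\frac14,c+\frac14]$. Thus $f(c)\le2\gamma$ for $\frac14\le c\le\frac34$.

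Let $\theta\in\{\frac14,\frac12\}$. We say that the man of $e$ \dft{discards} $e$ if $a_e\ge\theta+\frac14$, and that the woman of $e$ discards it if $1-b_e\le\theta$. Each player discards a final segment of his or her list. An edge \dft{survives} if neither endpoint discards it.

If $e$ survives for both values of $\theta$, then $\frac12$ is in the interior of $P_e$. This happens for at most one edge of each man. We always choose the value of $\theta$ with fewer survivors. If there are $t$ edges and at most $\nu$ players, then at most $(t+\nu)/2$ edges survive.

\begin{lem}[Few unmatched discarders]\label{lem:discard}
Let $U$ be the set of players who discard an edge. Every stable matching of the surviving instance leaves at most $48\gamma$ players of $U$ unmatched.
\end{lem}
\begin{proof}
Let $J=[\theta,\theta+\frac14]$, and put
\[
p_e=4\abs{P_e\cap J},\qquad q_e=4\abs{Q_e\cap J},\qquad u_e=\min\{p_e,q_e\}.
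\]
Then $u$ vanishes on discarded edges, and $u(v)\le1$ for all $v$. Let $\lambda_v=p(v)-u(v)$ for a man, and $\lambda_v=q(v)-u(v)$ for a woman. We have
\[
\sum_v\lambda_v=\sum_e\abs{p_e-q_e}\le4\left(f(\theta)+f(\theta+\tfrac14)\right)\le16\gamma.
\]
The intervals of a player $v\in U$ cover $J$, so $u(v)=1-\lambda_v$ for such a player.

Let $e$ join a man $v$ and a woman $w$. The edges that $v$ weakly prefers to $e$ tile $[0,a_e+x_e]$. Those that $w$ strictly prefers tile $[1-b_e,1]$. These two intervals cover $J$, because $s_e>0$. Hence $(Du)_e\ge1-\lambda_v-\lambda_w$.

Let $z$ be a stable matching of the surviving instance. Then $z^{\top}Du\ge\frac12\sum_v z(v)-16\gamma$ and $u^{\top}Dz\ge\frac12\sum_v u(v)$. By \eqref{eq:identity},
\[
\sum_v\Big(u(v)\big(1-z(v)\big)+z(v)\big(1-u(v)\big)\Big)\le32\gamma.
\]
All terms are nonnegative, and an unmatched $v\in U$ contributes $1-\lambda_v$. The bound follows.
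\end{proof}

Call an instance \dft{cyclic} if it has equally many men and women, and every player has a last edge which is the first edge of its other endpoint.

\begin{lem}[Both sides discard]\label{lem:spread}
Suppose a cyclic instance has $t$ edges and at most $\nu$ players. Let $\mu=k/t$ and $\beta=k/(400\nu)$ satisfy the hypotheses of Lemma \ref{lem:solver}. Then the women discard at least $t/320-20\nu$ edges, and so do the men.
\end{lem}
\begin{proof}
If $e$ is the last edge of $v$, then $x(v)=(Dx)_e\ge1$. By \eqref{eq:flux}, $f$ is therefore constant on $[0,1]$. Its value is $K=\frac12\sum_v(x(v)-1)$. By Lemma \ref{lem:solver} and \eqref{eq:identity},
\[
\frac k2\le\gamma=\frac12\sum_v x(v)\big(x(v)-1\big)\le5K.
\]
Let $F$ be the set of edges with $1-b_e-x_e<\frac18$. Only these contribute to $f$ on $[0,\frac18]$. Since $\sum_e x_e\le5\nu/2$,
\[
\frac k{80}\le\frac K8\le\sum_{e\in F}x_es_e\le2\mu\abs F+\frac{5\beta\nu}2=2\mu\abs F+\frac k{160}.
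\]
Thus $\abs F\ge t/320$. At most $20\nu$ edges have $x_e>\frac18$. The other edges of $F$ satisfy $1-b_e<\frac14\le\theta$, so their women discard them. For the men, use $[\frac78,1]$ and the edges with $a_e+x_e>\frac78$.
\end{proof}

\subsection{The \FractionalSplit\ subroutine}

\begin{proof}[Proof of Lemma \ref{lem:fractional}]
Let the network have $g$ gates, and put $\nu=8N$. If $g\le13440\,\nu$, use \GreedySplit. Assume otherwise.

\emph{The instance.} Cut the tracks into pieces of at most $\lfloor g/k\rfloor-2$ arcs. This adds at most $3k$ tracks. At each gate, equally many tracks end and begin. Pair them arbitrarily, so that every track has one successor and one predecessor. Wherever a track and its successor have the same color, insert an empty track of the other color between them. There are now at most $2(N+3k)\le\nu$ tracks.

The blue tracks are the men of an instance $I_0$, and the red tracks are its women. Each gate gives an edge between the two tracks containing its outgoing arcs. Each track is also joined to its successor by an edge, called a \emph{link}. A track ranks first the link from its predecessor, then the tails of its arcs in order, and last the link to its successor. The instance is cyclic. It has $t$ edges with $g\le t\le g+\nu$, and its degrees are at most $g/k$. Fix $\mu=k/t$ and $\beta=k/(400\nu)$.

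\emph{The matching.} Obtain $I_{j+1}$ from $I_j$ by applying Lemma \ref{lem:solver} with these parameters and keeping the surviving edges. Each time, $\gamma\le2\mu t+5\beta\nu/2\le3k$. After $\ell=O(\log m)$ repetitions, with $\ell\ge1$, at most $2\nu$ edges remain.

Run the Gale--Shapley algorithm on $I_\ell$, with all free men proposing simultaneously. Stop when at most $k$ free men have untried edges, which takes at most $2\nu/k$ iterations. Let $M$ be the current matching and $X_\ell$ the set of those men. Then $M$ is $X_\ell$-stable in $I_\ell$. In total we have used $\Ot(N/k)$ light computations.

Let $X$ consist of $X_\ell$ and all players outside $V(M)$ who ever discarded an edge. If $v$ discarded $e$, then either $v\in X$ or $M$ dominates $e$ at $v$. So $M$ is $X$-stable in $I_0$.

To bound $\abs X$, let $M_j$ be a stable matching of $I_j$. Let $Y_j$ be the set of players who discard an edge of $I_j$ and are unmatched in $M_{j+1}$. Lemma \ref{lem:discard} gives $\abs{Y_j}=O(k)$. The matching $M_{j+1}$ is $Y_j$-stable in $I_j$. So Lemma \ref{lem:lipschitz} gives $\abs{V(M_j)\triangle V(M_{j+1})}=O(k)$, and likewise $\abs{V(M_\ell)\triangle V(M)}\le2k$. Every player of $X$ lies in $X_\ell$, in some $Y_j$, or in one of these symmetric differences. Therefore $\abs X=O(k\log m)$.

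\emph{The prefix set.} A player $v$ is \emph{settled before} $e$ if $v\in X$ or $M$ dominates $e$ at $v$. The player is \emph{settled after} $e$ if $v$ is settled before $e$ or $e\in M$. A woman has bit $1$ where she is settled and $0$ elsewhere. A man has bit $0$ where he is settled and $1$ elsewhere. Put an arc leaving a gate $e$ into $S$ if its track has bit $1$ after $e$.

At a gate in $M$, the bits of the man and the woman change from $(1,0)$ to $(0,1)$. At any other gate they are unchanged, and by $X$-stability they are not $(1,0)$. Thus $S$ is a prefix set, and $\mathrm{out}_S(e)$ is the sum of the two bits before $e$.

These two bits also give the memberships of the arcs entering $e$, unless a bit changes across a link. So consider a link from $T$ to its successor $T'\notin X$. If the link is in $M$, then $T$ is unsettled before it and $T'$ is settled after it. If not, then $T'$ is unsettled after it, and $X$-stability forces $T$ to be settled before it. The two tracks have opposite colors, so in both cases their bits agree. Hence $\partial(S)\le\abs X$.

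Finally, a gate discarded by its woman has its red arc in $S$. A gate discarded by its man has its blue arc outside $S$. Apply Lemma \ref{lem:spread} to $I_0$ and subtract the links. There are at least $g/320-21\nu\ge g/640$ gates of each kind, so $S$ is an $O(k\log m)$-split.
\end{proof}

\subsection{Round guarantee}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
In one round the women send their ranks to the men. Apply Lemma \ref{lem:reduction}, and run \Schedule\ with \FractionalSplit\ and $k=\lceil n^{1/4}\rceil$. By Lemma \ref{lem:schedule}, all widths are bounded by some $N=\Ot(n)$, and the networks on each of the $O(\log n)$ levels have total size $\Ot(n^2)$.

Run the calls on each level in lockstep. By Lemmas \ref{lem:fractional} and \ref{lem:sim}(b), the splits take $\Ot(n/k)$ rounds. The switches take $\Ot(k)$ searches and light computations. By Lemma \ref{lem:search}(b), these need $\Ot(k\sqrt n)$ rounds. Both terms are $\Ot(n^{3/4})$.
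\end{proof}

\begin{rem}
We do not claim that either exponent is optimal. The lower bound of \cite{GNOR19} implies a run-time of $\tilde\Omega(n)$, which leaves a factor of about $\sqrt n$. The two parts of Theorem \ref{thm:main} are achieved by different algorithms. Both use the completeness of the communication network, and we leave open the case in which players with incomplete lists may communicate only with acceptable partners.
\end{rem}

\appendix

\section{Computing the fractional matching}\label{sec:solver}

We use the proximal point method with an entropy distance. Each implicit step is computed by a contraction, as in \cite{PSS22}.

\begin{proof}[Proof of Lemma \ref{lem:solver}]
Let $\alpha=\beta/\ln(400/\mu)$, and define
\[
G_e(x)=(Dx)_e-1-\frac\mu{x_e}-\alpha\ln\frac{10}{x_e}.
\]
We will approximate a zero of $G$. Consider the regions
\[
\mathcal R=\{x: x_e\ge\mu/20,\ x(v)\le5\text{ for all }e,v\},\qquad
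\mathcal R'=\{x: x_e\ge\mu/40,\ x(v)\le10\text{ for all }e,v\}.
\]
On $\mathcal R'$ we have $0\le\alpha\ln(10/x_e)\le\beta$ and $\abs{G_e}\le42$. We also have
\[
\sum_{e'}\abs{\frac{\partial G_e}{\partial\ln x_{e'}}}\le(Dx)_e+\frac\mu{x_e}+\alpha\le61.
\]
The region $\mathcal R'$ is convex in logarithmic coordinates. So on it, $G$ is $61$-Lipschitz in the maximum norm as a function of $\ln x$.

\emph{One step.} Let $\eta=1/200$ and $x\in\mathcal R$. The map $\xi\mapsto\ln x-\eta G(e^{\xi})$ sends the ball of radius $\frac12$ about $\ln x$ into itself, and contracts it by a factor less than $\frac12$. Let $\tau\le\frac1{10}$ be inverse polynomial. Iterating the map $O(\log n)$ times with $O(\log n)$-bit precision gives $x'\in\mathcal R'$ with
\begin{equation}\label{eq:step}
\ln x'=\ln x-\eta\big(G(x')+r\big),\qquad\|r\|_\infty\le\tau.
\end{equation}
We store the logarithms. Evaluating $G$ needs only prefix sums and arithmetic, so a step is light.

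\emph{The step stays in $\mathcal R$.} If $x'_e<\mu/20$, then $G_e(x')\le-1$. Then \eqref{eq:step} gives $x'_e>x_e\ge\mu/20$, a contradiction.

Next, $x'_e-x_e\le x'_e\ln(x'_e/x_e)=-\eta x'_e(G_e(x')+r_e)$. Sum this over the edges at a player $v$, and write $y=x'(v)$. The preferences of $v$ alone give $\sum_{e\ni v}x'_e(Dx')_e\ge y^2/2$. Since $\mu\deg v\le1$, we obtain
\[
y-x(v)\le\eta\left(2.1\,y+1-y^2/2\right).
\]
The right side is negative for $y\ge5$, so $y\le5$.

In particular, the exact step, with $r=0$, maps the compact convex set $\mathcal R$ continuously into itself. By Brouwer's theorem it has a fixed point $x^*$, and $G(x^*)=0$.

\emph{Convergence.} Define
\[
\Phi(x)=\sum_e\left(x^*_e\ln\frac{x^*_e}{x_e}-x^*_e+x_e\right)\ge0.
\]
By \eqref{eq:identity}, $w^{\top}Dw\ge0$ for every vector $w$. The function $-\mu/x_e$ is increasing. Hence
\[
\langle x'-x^*,G(x')\rangle\ge\alpha\sum_e(x'_e-x^*_e)\ln\frac{x'_e}{x^*_e}\ge\alpha\Phi(x').
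\]
Let $\nu$ be the number of players, so that $\|x'-x^*\|_1\le5\nu$. Using $x_e-x'_e\ge-x'_e\ln(x'_e/x_e)$ and \eqref{eq:step}, we get
\[
\Phi(x)-\Phi(x')\ge\sum_e(x^*_e-x'_e)\ln\frac{x'_e}{x_e}\ge\eta\alpha\Phi(x')-5\nu\eta\tau.
\]
Start from the point of $\mathcal R$ with all coordinates equal to $\mu$, where $\Phi$ is polynomially bounded. After $T$ steps, $\Phi$ is at most $(1+\eta\alpha)^{-T}$ times its initial value, plus $5\nu\tau/\alpha$. With a suitable $\tau$ and $T=O(\alpha^{-1}\log n)=\Ot(1/\beta)$, this is below any prescribed inverse polynomial.

Since $x^*_e\ge\mu/20$, we can in this way make $\|\ln x-\ln x^*\|_\infty$ small enough that $\|G(x)\|_\infty\le\mu/20$. Then
\[
x_es_e=\mu+\alpha x_e\ln\frac{10}{x_e}+x_eG_e(x)\in\left[\tfrac34\mu,\ \tfrac54\mu+\beta x_e\right].
\]
Rounding the coordinates of $x$ down to $O(\log n)$ bits leaves these products within the bounds of the lemma.
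\end{proof}

\end{document}
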